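\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\bD}{\mathbb D}\newcommand{\fB}{\mathfrak B}
\newcommand{\cP}{\mathcal P}\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\gamma}\newcommand{\G}{\Gamma}\newcommand{\eps}{\varepsilon}
\newcommand{\bfe}{\mathbf e}\newcommand{\bfo}{\mathbf o}
\DeclareMathOperator{\meas}{meas}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Pair correlation for lengths of closed geodesics]
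{On the Pair Correlation Density for Lengths of Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every closed hyperbolic surface of genus $g\ge3$, we prove that the lengths of closed geodesics have Poisson pair correlation, once one discards the pairs whose lengths have the same first variation in Teichm\"uller space up to an exponentially small error. For lengths up to $L$, the asymptotic formula holds with a power saving in windows as small as $e^{-(2-2/g-\eps)L}$, far below the mean spacing. In particular, the full length spectrum has nonzero gaps this small and shows no level repulsion. In large genus we also treat higher correlations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a closed hyperbolic surface of genus $g$, viewed as a point of the Teichm\"uller space $\cT_g$, which has dimension $d=6g-6$. Let $\cP$ be the set of unoriented primitive closed geodesics, and let $\ell_\g=\ell_\g(X)$ be the length of $\g\in\cP$. By the prime geodesic theorem, the number of lengths up to $L$ is asymptotic to
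\[
\Lambda(L):=\int_1^L D(t)\,dt,\qquad D(t):=\frac{e^t}{2t},
\]
so the numbers $x_\g:=\Lambda(\ell_\g)$ have mean spacing one.

The spacing statistics of the \emph{angles} in a hyperbolic lattice are now understood. Kelmer and Kontorovich \cite{KK} found their pair correlation, as conjectured in \cite{BPZ}, and higher dimensions and all local statistics followed in \cite{RS,MV}. Much less is known about \emph{lengths}. Their correlations matter in quantum chaos, since the trace formula relates them to those of the Laplace spectrum \cite{A+,SR}. Apart from systematic multiplicities, one expects the lengths of a generic chaotic system to look locally like a Poisson process; see \cite{HS} for experiments on billiards.

The rigorous results on a fixed surface concern much coarser scales than the mean spacing $e^{-L+o(L)}$. Pollicott and Sharp \cite{PS} count pairs, ordered by word length, whose lengths differ by an amount in a subexponentially shrinking interval; see also \cite{PP}. Dolgopyat and Jakobson \cite{DJ} show that the nonzero gaps are at least $e^{-CL^2}$ for almost every $X$, and that there is no exponential lower bound for topologically generic $X$. Poisson statistics are known if one first lets $g\to\infty$ with $L$ fixed \cite{MP}; see also \cite{Ru,Hu}. Here we fix the surface, and go down to the mean spacing and beyond.

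Some lengths coincide on all of $\cT_g$, with unbounded multiplicity \cite{Ra}, and others nearly coincide, like the partner orbits of \cite{SR}. We set such pairs aside as follows. Fix $\sigma>0$, and call $\g,\g'$ \emph{twins} at $X$ if
\[
\|d\ell_\g-d\ell_{\g'}\|_X\le e^{-\sigma\max(\ell_\g,\ell_{\g'})}
\]
in the Weil--Petersson norm. Put
\[
\cN_L(\delta):=\#\big\{\{\g,\g'\}\subset\cP\text{ not twins}:\ \ell_\g,\ell_{\g'}\le L,\ |\ell_\g-\ell_{\g'}|\le\delta\big\},
\]
and define the pair correlation distribution by
\begin{equation}\label{eq:R2}
R_2(\xi):=\lim_{L\to\infty}\frac{\#\big\{\{\g,\g'\}\text{ not twins}:\ \ell_\g,\ell_{\g'}\le L,\ |x_\g-x_{\g'}|\le\xi\big\}}{\Lambda(L)}.
\end{equation}
``Almost every'' refers to the Lebesgue measure class on $\cT_g$.

\begin{thm}\label{thm:1}
Let $g\ge3$ and $0<\sigma\le\frac1{100}$. For almost every $X\in\cT_g$, the limit \eqref{eq:R2} exists for all $\xi>0$, and
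\[
R_2(\xi)=\xi .
\]
Thus the pair correlation density is identically $1$. Moreover, there is $c>0$ such that
\begin{equation}\label{eq:main}
\cN_L(\delta)=\delta\int_1^LD(t)^2\,dt\cdot\big(1+O_X(e^{-cL})\big),
\end{equation}
uniformly for $e^{-(2-2/g-14\sigma)L}\le\delta\le e^{-L/2}$.
\end{thm}

If $\g,\g'$ are not twins, then the analytic function $\ell_\g-\ell_{\g'}$ is nonzero almost everywhere. This gives the following consequences for the full length spectrum.

\begin{cor}\label{cor:1}
Let $g\ge3$. The following hold for almost every $X\in\cT_g$.
\begin{enumerate}
\item There is no level repulsion: for all $0<\xi_1<\xi_2$,
\[
\liminf_{L\to\infty}\frac{\#\{\{\g,\g'\}:\ \ell_\g,\ell_{\g'}\le L,\ \xi_1<|x_\g-x_{\g'}|\le\xi_2\}}{\Lambda(L)}\ge\xi_2-\xi_1 .
\]
\item For every $\eps>0$ and all large $L$, there are lengths $\ell_\g,\ell_{\g'}\le L$ with
\[
0<|\ell_\g-\ell_{\g'}|\le e^{-(2-2/g-\eps)L}.
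\]
\end{enumerate}
\end{cor}

\begin{rmk}
On every surface, twins form an exponentially small proportion of the pairs with lengths near $L$ (Proposition \ref{prop:sum} and Lemma \ref{lem:count}). We expect that they also contribute nothing to \eqref{eq:R2} for almost every $X$, but we do not prove this. For the count of \emph{all} pairs we therefore obtain the Poisson value only as a lower bound.
\end{rmk}

\begin{rmk}
An exceptional set is necessary. If $X$ is derived from a quaternion algebra, then distinct lengths up to $L$ are $\gg e^{-L/2}$ apart; see \cite{LS}.
\end{rmk}

\begin{rmk}
The smallest gap up to $L$ in a Poisson process of intensity $D$ is $e^{-(2+o(1))L}$, so the exponent $2-2/g$ approaches the predicted one as $g$ grows. For $g=2$ it equals $1$, and the method just misses the mean spacing.
\end{rmk}

More parameters give access to more correlations. Call $\g_0,\dots,\g_{k-1}$ \emph{independent} at $X$ if
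\[
\Big\|\sum_{i=1}^{k-1}c_i\,(d\ell_{\g_i}-d\ell_{\g_0})\Big\|_X>e^{-\sigma\ell_{\g_0}}
\quad\text{for all unit vectors }(c_i)\in\R^{k-1}.
\]

\begin{thm}\label{thm:2}
Let $k\ge3$, $g\ge25k^3$ and $0<\sigma\le1/(1000k^3)$. For almost every $X\in\cT_g$ and every box $\mathcal R\subset\R^{k-1}$, the number of independent $k$-tuples with $\ell_{\g_0}\le L$ and $(x_{\g_i}-x_{\g_0})_{1\le i<k}\in\mathcal R$ is $(\vol(\mathcal R)+o(1))\Lambda(L)$.
\end{thm}

\subsection{Outline}

As in Sarnak's work on flat tori \cite{Sa}, we estimate a variance over the parameter space. Each pair $P=(\g,\g')$ defines a hypersurface $F_P=0$ in $\cT_g$, where $F_P:=\ell_{\g'}-\ell_\g$, and we are counting the hypersurfaces that pass near $X$. Two hypersurfaces that cross transversally contribute essentially nothing to the variance. The difficulty is to show that near-tangencies have probability below $e^{-L}$. This calls for exponential sums in the \emph{gradients} of the lengths, with a much larger saving than the small power given by Dolgopyat's method \cite{Do}.

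Fix a cube $\cU\subset\cT_g$ in Fenchel--Nielsen coordinates, and put
\[
V_\g:=(\ell_\g,\nabla\ell_\g)\in\R^{1+d},\qquad \cP_L(X):=\{\g\in\cP:|\ell_\g(X)-L|\le3\}.
\]
The key estimate is square-root cancellation, and it holds on every surface.

\begin{prop}\label{prop:sum}
For every $\eps>0$ there is $c>0$ such that the following holds for all large $L$ and all $X$ near $\cU$. One can discard at most $e^{(1-c)L}$ elements of $\cP_L(X)$, calling the others \emph{regular}, and find a finite measure $\mu\ge\sum_{\g\ \mathrm{regular}}\delta_{V_\g(X)}$ on $\R^{1+d}$ such that
\begin{equation}\label{eq:muhat}
|\widehat\mu(\theta)|\le e^{\eps L}\big(e^L\,\mathbf 1_{\{|\theta|\le e^{\eps L}\}}+|\theta|\,e^{L/2}\big)\qquad(\theta\in\R^{1+d}).
\end{equation}
\end{prop}

For the lengths alone, a bound of this strength comes from the trace formula; see \cite{Ts} for the corresponding spectral bound for contact Anosov flows. To handle the gradients we sum over a geodesic one block at a time. Each block interacts bilinearly with the block a distance $\log|\theta|$ ahead, and the large sieve saves a square root. The scheme resembles the butterfly factorization of oscillatory kernels \cite{CDY}, and linearizing long products block by block is familiar from \cite{BD}. The bilinear approximation fails when a directional derivative of the length of the intervening segment is near one critical value. By the central limit theorem this rarely happens along most geodesics.

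After some preliminaries in \S\ref{sec:prelim}, we discard the irregular geodesics in \S\ref{sec:irreg} and prove Proposition \ref{prop:sum} in \S\ref{sec:sum}. In \S\ref{sec:avg} we deduce a smoothed form of Theorem \ref{thm:1}. To state it, put $\beta:=e^{-\sigma L}$. Fix a smooth $\chi:\R^d\to[0,1]$ which vanishes near $0$ and equals $1$ outside a compact set. Let $\psi$ be supported in $[L-2,L+2]$, with $\psi^{(j)}\ll_j\beta^{-j}$ for $j\ge0$, and set
\[
W_P:=\psi(\ell_\g)\,\psi(\ell_{\g'})\,\chi(\nabla F_P/\beta).
\]

\begin{prop}\label{prop:avg}
Let $g\ge3$, $0<\sigma\le\frac1{100}$ and $\beta^{-13}e^{-(2-2/g)L}\le\delta\le e^{-L/3}$. Let $\varphi$ be supported in $[-2\delta,2\delta]$, with $\|\varphi^{(j)}\|_1\ll_j(\beta\delta)^{-j}$ for $j\ge0$. Then
\[
\int_\cU\Big|\sum_{P\in\cP^2}W_P\,\varphi(F_P)-\int\varphi\int\psi^2D^2\Big|\,dX\ll e^{(2-c)L}.
\]
\end{prop}

The two theorems are proved in \S\ref{sec:thm1} and \S\ref{sec:thm2}.

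\subsection{Notation}

From now on $X$ lies in a fixed compact neighborhood of $\cU$, and $L$ is large. Implied constants and the positive constants $c,C$ may depend on this neighborhood, and in \S\S\ref{sec:avg}--\ref{sec:thm2} on $\sigma$, $k$ and the bounds for the test functions. A quantity is \emph{negligible} if it is $O_A(e^{-AL})$ for every $A$. For a cube $\Delta$, we write $2\Delta$ for the concentric cube of twice the side, and similarly $3\Delta$.

\section{Preliminary Computations}\label{sec:prelim}

We use the prime geodesic theorem in the uniform form of \cite[Theorem 2]{WX}. Since $\lambda_1(X)$ is bounded below on compact sets, it gives
\begin{equation}\label{eq:pgt}
\#\{\g:\ell_\g\le t\}=\int_1^tD_X+O(e^{5t/6}),\qquad D_X(t)=D(t)(1+O(e^{-ct})).
\end{equation}
In particular, for intervals $I\subset[L-5,L+5]$,
\begin{equation}\label{eq:short}
\#\{\g:\ell_\g\in I\}\ll|I|\,e^L\qquad\text{if }|I|\gg e^{-L/7}.
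\end{equation}
Each $\ell_\g$ extends to quasi-Fuchsian space as a holomorphic function with positive real part. The Borel--Carath\'eodory and Cauchy inequalities then give
\begin{equation}\label{eq:deriv}
\partial^\alpha\ell_\g\ll_\alpha\ell_\g .
\end{equation}

Represent $X$ by a smoothly varying hyperbolic metric $h_X$ on a fixed surface with fundamental group $\G$. Choose smoothly varying developing maps, with holonomies $\pi_X:\G\to G=\PSL_2(\R)$. For a unit vector $\bfe\in\R^d$, define a smooth function on the unit tangent bundle by
\[
f_\bfe(v):=\tfrac12(\partial_\bfe h_X)(v,v).
\]
By the first variation formula, the derivative $\partial_\bfe$ of the length of a closed geodesic, or of a geodesic segment with fixed endpoints, is the integral of $f_\bfe$ along it. Two segments in the universal cover whose endpoints are a bounded distance apart converge exponentially away from their ends. Hence
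\begin{equation}\label{eq:fellow}
\text{the integrals of $f_\bfe$ over two such segments differ by $O(1)$.}
\end{equation}

\begin{lem}\label{lem:level}
Let $\Delta\subset\R^d$ be a cube of side $\rho$, and let $F:3\Delta\to\R^m$ be smooth, $m\le d$. Suppose that $\|dF-J\|\le c_d\,\alpha$, where $c_d$ is small and $J$ is a constant matrix whose $m$ singular values are at least $\alpha$. Then
\begin{equation}\label{eq:levela}
\int_\Delta|\Phi(F)|\ll\rho^{d-m}\alpha^{-m}\|\Phi\|_1 .
\end{equation}
If $\Phi$ is supported in $|u|\le\alpha\rho$, then also
\begin{equation}\label{eq:levelb}
\int_\Delta|\Phi(F)|\ll\|\Phi\|_1\,(\alpha\rho)^{-m}\meas\{X\in3\Delta:|F(X)|\le2\alpha\rho\}.
\end{equation}
\end{lem}
\begin{proof}
Rotate so that $J=(J_0,0)$ with $J_0$ invertible. On each slice parallel to the first $m$ coordinates, the differential of $J_0^{-1}F$ is close to the identity. So $F$ is injective there, and the integral is $\ll\rho^{d-m}|\det J_0|^{-1}\|\Phi\|_1$. This gives \eqref{eq:levela}.

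For \eqref{eq:levelb} we may assume $|F(X_0)|\le\alpha\rho$ for some $X_0\in\Delta$. The image of each slice passing within $\rho/2$ of $X_0$ contains the ball of radius $\alpha\rho/8$ about $F(X_0)$. Hence the measure in \eqref{eq:levelb} is $\gg\rho^{d-m}(\alpha\rho)^m|\det J_0|^{-1}$.
\end{proof}

Next is a form of the double large sieve of Bombieri and Iwaniec \cite{BI}.

\begin{lem}\label{lem:sieve}
Let $\vartheta\in\R$, $|\vartheta|\ge1$. Let the points $\alpha_x,\alpha'_y\in[-1,1]$ carry weights $m_x,m'_y\ge0$. Suppose that in any interval of length $1/|\vartheta|$ the total weights are at most $P$ and $P'$, respectively. Then
\[
\sum_ym'_y\Big|\sum_xm_xc_xe^{2i\vartheta\alpha_x\alpha'_y}\Big|^2\ll|\vartheta|PP'\sum_xm_x|c_x|^2 .
\]
\end{lem}
\begin{proof}
Take a Schwartz function $\phi$ with $|\phi|\ge1$ on $[-1,1]$ and spectrum in $[-1,1]$. Then $H(t)=\phi(t)\sum_xm_xc_xe^{2i\vartheta\alpha_xt}$ has spectrum in $[-3|\vartheta|,3|\vartheta|]$. By the Plancherel--P\'olya inequality, the left side is $\ll|\vartheta|P'\|H\|_2^2$. Only terms with $|\alpha_x-\alpha_{x'}|\le1/|\vartheta|$ contribute to $\|H\|_2^2$, so this is $\ll P\sum m_x|c_x|^2$.
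\end{proof}

Finally, we record some identities for elements $u\in G$ written in the form
\[
u(z)=\xi_u+\frac{q_uz}{1+\eta_uz},\qquad q_u=e^{-\lambda_u}.
\]
Minus the logarithm of the derivative of this map is $\tau_u(z):=\lambda_u+2\log(1+\eta_uz)$. A direct computation gives
\begin{gather}
\xi_{uv}=u(\xi_v),\qquad \eta_{uv}=\eta_v+\frac{q_v\eta_u}{1+\eta_u\xi_v},\qquad \tau_{uv}(z)=\tau_u(v(z))+\tau_v(z),\label{eq:comp}\\
\tau_x(u(z))=\tau_x(\xi_u)+2\log\Big(1+q_u\cdot\frac{\eta_x}{1+\eta_x\xi_u}\cdot\frac z{1+\eta_uz}\Big).\label{eq:bil}
\end{gather}
In particular, $\lambda_{uv}=\lambda_u+\lambda_v+2\log(1+\eta_u\xi_v)$.

\section{Discarding Irregular Geodesics}\label{sec:irreg}

Let $b,H\ge1$, and orient each geodesic arbitrarily. Call $\g\in\cP_L(X)$ \emph{regular} if, for all unit vectors $\bfe$, all $y\in\R$ and all $T\in[\sqrt L,L/2]$,
\begin{equation}\label{eq:reg}
\meas\Big\{t\in\R/\ell_\g\Z:\ \Big|\int_t^{t+T}f_\bfe(\dot\g)-y\Big|\le H\Big\}\le\frac{\ell_\g}b .
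\end{equation}

\begin{prop}\label{prop:irreg}
There is $c=c(b,H)>0$ such that, for large $L$, at most $e^{(1-c)L}$ elements of $\cP_L(X)$ are irregular.
\end{prop}

Fix a point $\bfo$ of the universal cover, and let $C_1$ exceed twice the diameter of every $X$ under consideration.

\begin{lem}\label{lem:clt}
Given $H',\varpi>0$, there is a finite set of numbers $A\ge1$ such that, for each $(X,\bfe)$, one of them satisfies
\[
\sup_y\#\Big\{a\in\G:\ |\dist(\bfo,a\bfo)-A|\le C_1,\ \Big|\int_{[\bfo,a\bfo]}f_\bfe-y\Big|\le H'\Big\}\le\varpi e^A .
\]
\end{lem}
\begin{proof}
To each such $a$, attach the unit vectors based within distance $1$ of $\bfo$ whose geodesic is within $C_1+2$ of $a\bfo$ at time $A$. These sets have Liouville measure $\gg e^{-A}$ and bounded overlap. By \eqref{eq:fellow}, the count is at most $Ce^A$ times the Liouville probability that $|\int_0^Af_\bfe-y|\le H'+C$.

The function $f_\bfe$ has mean zero, since the area is constant on $\cT_g$. It is not a coboundary, since the differentials $d\ell_\g$ span the cotangent space \cite{Wo}. By the central limit theorem for geodesic flows \cite{Rt}, $A^{-1/2}\int_0^Af_\bfe$ therefore converges in law to a nondegenerate Gaussian. So the probability above tends to $0$ as $A\to\infty$, uniformly in $y$. If we choose $A$ for $H'+1$ in place of $H'$, it works in a neighborhood of $(X,\bfe)$. The lemma follows by compactness.
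\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irreg}]
After replacing $H$ by $H+1$, we need only consider $L^{O(1)}$ triples $(\bfe,y,T)$. Fix one, and take $A$ from Lemma \ref{lem:clt} with $H'=H+C$ and $\varpi$ to be chosen. Put $k_0=\lfloor(L-3)/A\rfloor$.

Suppose that \eqref{eq:reg} fails. By averaging over the origin of $\g$, we may assume that at least $L/(3Ab)$ integers $k\in[T/A,k_0]$ satisfy
\begin{equation}\label{eq:hit}
\Big|\int_{kA-T}^{kA}f_\bfe(\dot\g)-y\Big|\le H+1 .
\end{equation}
Lift $\g$ so that it starts within $C_1/2$ of $\bfo$. Choose $a_1,\dots,a_{k_0}\in\G$ such that $a_1\cdots a_k\bfo$ is within $C_1/2$ of $\g(kA)$, and let $a_1\cdots a_{k_0+1}$ be the translation along the lift. These elements determine $\g$, and each has at most $Ce^A$ possible values.

By \eqref{eq:fellow}, $a_1,\dots,a_{k-1}$ determine the integral over $[kA-T,(k-1)A]$ up to $O(1)$. If \eqref{eq:hit} holds, they therefore determine $\int_{[\bfo,a_k\bfo]}f_\bfe$ to within $H'$, which leaves at most $\varpi e^A$ values for $a_k$. Summing over the possible sets of such $k$, we find at most
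\[
2^{k_0}(Ce^A)^{k_0+1}\varpi^{L/(3Ab)}
\]
geodesics. With $\varpi=(2eC)^{-3b}$, this is $\ll_Ae^{L-L/A}$.
\end{proof}

\section{Estimating the Exponential Sum}\label{sec:sum}

We now prove Proposition \ref{prop:sum}. Fix $X$. Take $b$ large in terms of $\eps$, then an integer $B\ge b$ large in terms of $b$, then $H$, and finally $L$. In this section, implied constants are independent of $b$ and $B$ unless marked with a subscript $b$, in which case they may depend on both. Let $M$ be a multiple of $B$ with $M\sim\sqrt L$, and let $R$ be the largest multiple of $M$ with $Rb\le L$.

\subsection{Chains}

Fix a finite set $\Omega\subset G$ such that $G=\pi_X(\G)\,\Omega\,\mathcal O$, where $\mathcal O$ is a sufficiently small fixed neighborhood of the identity. For $\omega,\omega'\in\Omega$, the \emph{alphabet} $\cA(\omega,\omega')$ consists of the \emph{letters}
\[
w=\omega^{-1}\pi_X(a)\,\omega',\quad a\in\G,\qquad\text{with}\quad|\xi_w|,|\eta_w|\le\tfrac1{100},\quad|\lambda_w-b|\le1 .
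\]
A letter is a smooth function of the surface, with $\omega,a,\omega'$ held fixed. A \emph{chain} consists of $\omega_0,\dots,\omega_R=\omega_0$ and letters $w_j\in\cA_j:=\cA(\omega_{j-1},\omega_j)$, with indices read modulo $R$. A \emph{word} $u$ is a product of letters from consecutive alphabets, and $|u|$ is the number of its letters. To a chain we attach $V=(\ell,\nabla\ell)$, where $\ell$ is the translation length of $w_1\cdots w_R$.

Every $\g\in\cP_L(X)$ arises from a chain. Indeed, let $\mathbf a_t$ be the map $z\mapsto e^{-t}z$, write a lift of $\dot\g$ as $t\mapsto\mathbf g\mathbf a_t$, and put $b_\g=\ell_\g/R=b+o(1)$. Write
\[
\mathbf g\mathbf a_{jb_\g}=\pi_X(\g_j)\,\omega_jo_j,\qquad \g_j\in\G,\ \omega_j\in\Omega,\ o_j\in\mathcal O,
\]
with $\omega_j$ and $o_j$ periodic in $j$. Then $w_j=o_{j-1}\mathbf a_{b_\g}o_j^{-1}$ defines a chain with $V=V_\g$, and distinct geodesics have distinct chains.

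\begin{lem}\label{lem:sep}
Each alphabet has at most $e^{b'}$ letters, where $b'=b+O(1)$ and $b'\ge b$. For words $u$ in given alphabets with $|u|\ge k$, confining $\xi_u$ to an interval of length $e^{-k(b+3)}$ leaves at most $C^k$ possibilities for the first $k$ letters. The same holds for $\eta_u$ and the last $k$ letters.
\end{lem}
\begin{proof}
If two letters of one alphabet have $|\xi_w-\xi_{w'}|\le e^{-b}$, then $w^{-1}w'$ is bounded in $G$. If $|\eta_w-\eta_{w'}|\le e^{-b}$, then $w'w^{-1}$ is bounded. In both cases, discreteness leaves $O(1)$ choices of $w'$ for each $w$; compare \cite[\S5]{KK}. This bounds the size of the alphabet.

If $\xi_{wv}$ lies in an interval $I$ with $|I|\le e^{-b}$, then $\xi_w$ is within $O(e^{-b})$ of $I$. So there are $O(1)$ choices of $w$, and each confines $\xi_v$ to an interval of length $e^{b+3}|I|$. Now iterate. The case of $\eta$ is symmetric, by \eqref{eq:comp}.
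\end{proof}

We keep track of derivatives in the algebra $\bD=\C[\iota]/(\iota^2)$, with the submultiplicative norm
\[
\|z_0+z_1\iota\|=|z_0|+\kappa|z_1|
\]
and closed unit ball $\fB$. Given a unit vector $\bfe$, we identify a function $\phi$ of the surface with $\phi(X)+\partial_\bfe\phi(X)\iota$. Choose $\kappa=\kappa(b)$ so small that, for every $\bfe$, all letters satisfy $\|\xi_w\|,\|\eta_w\|\le\frac1{50}$ and $\|\lambda_w-b\|\le2$. The identities \eqref{eq:comp} and \eqref{eq:bil} hold in $\bD$. By induction, all nonempty words satisfy
\begin{equation}\label{eq:words}
\begin{gathered}
\|\xi_u\|,\|\eta_u\|\le\tfrac1{20},\qquad \|\lambda_{wu}-\lambda_u-b\|,\ \|\lambda_{uw}-\lambda_u-b\|\le3,\\
\|u(z)-\xi_u\|\le2\|q_u\|\le2e^{-(b-3)|u|}\qquad(z\in\fB).
\end{gathered}
\end{equation}
In particular, $\|u(z)\|\le\frac1{10}$ on $\fB$.

For a subword $u=w_{j+1}\cdots w_k=o_j\mathbf a_{(k-j)b_\g}o_k^{-1}$ of the chain of $\g$, we have
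\begin{equation}\label{eq:window}
\lambda_{u,0}=(k-j)b_\g+O(1),\qquad \lambda_{u,1}=\int_{jb_\g}^{kb_\g}f_\bfe(\dot\g)+O_b(1).
\end{equation}
To see the second formula, note that $\dist(i,u(i))-\lambda_u$ is a smooth function of $(\xi_u,\eta_u,q_u)$, so its derivative is $O_b(1)$. The derivative of $\dist(i,u(i))$ is given by the first variation formula, up to bounded terms from the motion of the endpoints. Then apply \eqref{eq:fellow}.

\subsection{The measure $\mu$}

For a chain, let $Y_j\in\R^{1+d}$ consist of the value and gradient of $\tau_{w_j}(\xi_{w_{j+1}\cdots w_{j+M}})$. The \emph{type} of the chain consists of the sequence $(\omega_j)$ and, for each multiple $j$ of $M$, the following data:
\begin{itemize}
\item the sums $Y_{j+1}+\dots+Y_{j+k}$ for $k=B,2B,\dots,M$, rounded to $\Z^{1+d}$;
\item the sum for $k=M$, rounded to $L^{-1}\Z^{1+d}$.
\end{itemize}
The data at $j$ depend only on $w_{j+1},\dots,w_{j+2M}$. Since $|Y_j|$ is bounded in terms of $b$ alone, say by $C(b)$, the number of types is at most
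\[
|\Omega|^R\,(3BC(b))^{(d+1)R/B}\,L^{O(R/M)}=e^{O(R)}
\]
when $B$ is large in terms of $b$. By \eqref{eq:comp} and \eqref{eq:words}, a subword $u=w_{j+1}\cdots w_k$ with $|u|\le2R$ satisfies
\[
(\lambda_u,\nabla\lambda_u)=Y_{j+1}+\dots+Y_k+O_b(1).
\]
Consequently,
\begin{equation}\label{eq:type}
\text{the type and the position of $u$ determine $(\lambda_u,\nabla\lambda_u)$ up to $O_b(1)$.}
\end{equation}

Call a chain \emph{admissible} if it has the same type as the chain of a regular geodesic, and let $\mu$ be the sum of $\delta_V$ over all admissible chains. Its mass is at most $e^{L+O(R)}$, and $R\le L/b$. In view of Proposition \ref{prop:irreg}, it remains to prove that
\begin{equation}\label{eq:goal}
|\widehat\mu(\theta)|\le|\theta|\,e^{L/2+O(R)}\qquad\text{for }e^{\eps L}\le|\theta|\le e^{L/2}.
\end{equation}

\subsection{Good and bad steps}

Write $\theta=(t,s\bfe)$ with $s\ge0$, and put $\theta[z]=tz_0+sz_1$ for $z\in\bD$. Then $\theta\cdot V=\theta[\ell]$. For a word $u$ we have
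\begin{equation}\label{eq:lin}
\theta[q_uz]=\theta[q_u]z_0+s\,q_{u,0}z_1,\qquad\theta[q_u]=q_{u,0}(t-s\lambda_{u,1}).
\end{equation}
The strength of the interaction across $u$ is measured by
\[
\nu(u):=\sup_{z\in\fB}|\theta[q_uz]|=q_{u,0}\max\big(|t-s\lambda_{u,1}|,\ s/\kappa\big).
\]
By \eqref{eq:words}, adding a letter at either end of $u$ multiplies $\nu(u)$ by a factor between $e^{-b-3}$ and $e^{-b+3}$. Let $n$ be the least multiple of $B$ with $e^{-n(b-3)}\nu(\emptyset)\le1$. Then every word of $n$ letters has $\nu\le1$, and
\begin{equation}\label{eq:n}
2M\le n<R,\qquad nb\le\log|\theta|+O(R).
\end{equation}

Put $Z=e^{B(b-3)}$. Let $u_j'$ and $u_j$ be the shortest words $w_{j+1}w_{j+2}\cdots$ with $\nu\le Z$ and $\nu\le1$, respectively. Thus $u_j'$ is a prefix of $u_j$, and the position where $u_j'$ ends is nondecreasing in $j$. For $|u|\le R$ we have $\lambda_{u,1}\ll_bL$, and hence $\nu(u)\gg_b|\theta|q_{u,0}/L$. It follows that
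\begin{equation}\label{eq:long}
\lambda_{u_j',0}\ge\eps L/2,\qquad|u_j'|\ge2M .
\end{equation}
The \emph{steps} are the indices $j=n+B,n+2B,\dots,R$. A step $j$ is \emph{bad} if $s\,q_{u_j',0}>\kappa$, and \emph{good} otherwise.

\begin{lem}\label{lem:bad}
If $H$ is large in terms of $b$ and $B$, then an admissible chain has at most $R/(bB)$ bad steps.
\end{lem}
\begin{proof}
Let $j$ be bad and $u=u_j'$. From $\nu(u)\le Z$ we get $\kappa<sq_{u,0}\le\kappa Z$ and $|t-s\lambda_{u,1}|\le Zs/\kappa$. That is,
\[
\lambda_{u,0}=\log s+O_b(1),\qquad\lambda_{u,1}=t/s+O_b(1).
\]
By \eqref{eq:long}, $T:=\log s$ lies in $[\sqrt L,L/2]$. By \eqref{eq:type}, the same two estimates hold for the corresponding subword of a regular geodesic $\g$ of the same type. By \eqref{eq:window}, the interval $[jb_\g,(j+B)b_\g)$ then lies in the set in \eqref{eq:reg}, with $y=t/s$. These intervals are disjoint, so there are at most $\ell_\g/(bBb_\g)=R/(bB)$ of them.
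\end{proof}

\subsection{The recursion}

Fix the type, the set of bad steps, and the word $p=w_1\cdots w_n$. There are at most $e^{O(R)+b'n}$ choices. From now on, the alphabets at the positions $1,\dots,n$ modulo $R$ are the singletons given by $p$, and we sum over $v=w_{n+1}\cdots w_R$. By \eqref{eq:long}, the indicator function of the prescribed type and set of bad steps factors as
\[
I=I_nI_{n+B}\cdots I_R,
\]
where $I_j\in\{0,1\}$ depends only on $u_j'$.

We first cut the loop open. We have $\ell=\tau_{pv}(p(\zeta^*))$, where $\zeta^*$ is the attracting fixed point of $vp$. The function
\[
\Psi_v(\zeta)=e^{i\theta[\tau_{pv}(p(\zeta))]}
\]
is holomorphic on $\fB$. It is $O(1)$ there, by \eqref{eq:bil} and $\nu(p)\le1$. By Cauchy's formula, $\Psi_v(\zeta^*)$ is the average of $\Psi_v(\zeta^\circ)\,\mathcal G(\zeta^*)$ over the torus $|\zeta^\circ_0|=\kappa|\zeta^\circ_1|=\frac12$, where
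\[
\mathcal G(z)=(1-z_0/\zeta_0^\circ)^{-1}(1-z_1/\zeta^\circ_1)^{-1}.
\]
Moreover $\mathcal G(\zeta^*)=\mathcal G(vp(\zeta^\circ))+O(e^{-(b-3)R})$.

Fix $\zeta^\circ$. For $j=n,n+B,\dots,R$, for $\zeta\in\fB$, and for a word $u$ starting at position $j+1$ with $\nu(u)\le Z$, define
\[
S_j(u,\zeta):=\sum_{v\in\cA_{n+1}\cdots\cA_j}e^{-b'|v|}\,I_n\cdots I_j\ \mathcal G(vu(\zeta))\,e^{i\theta[\tau_{pv}(u(\zeta))]}.
\]
We have shown that
\begin{equation}\label{eq:open}
|\widehat\mu(\theta)|\le e^{Rb+O(R)}\big(\sup|S_R(p,\zeta^\circ)|+e^{-Rb}\big),
\end{equation}
where the supremum is over all the choices made. Clearly $S_j(uy,\zeta)=S_j(u,y(\zeta))$, and \eqref{eq:comp} gives
\begin{equation}\label{eq:rec}
S_j(u,\zeta)=I_j\sum_{x\in\cA_{j-B+1}\cdots\cA_j}e^{-b'B}\,e^{i\theta[\tau_x(u(\zeta))]}\,S_{j-B}(xu,\zeta).
\end{equation}
Put $S_j^*(u)=\sup_{\fB}|S_j(u,\cdot)|$ and
\[
\cE_j:=\sum_ue^{-b'|u|}S_j^*(u)^2,
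\]
where $u$ runs over the possible values of $u_j$. We will often use the following consequence of Lemma \ref{lem:sep}: for a set of words starting at one position, none a prefix of another, the weights $e^{-b'|u|}$ sum to at most $1$.

\begin{lem}\label{lem:step}
We have $\cE_n\ll1$, and $\cE_j\ll\cE_{j-B}$ at every step. At a good step,
\[
\cE_j\le e^{-Bb+O(B)}\,\cE_{j-B}.
\]
\end{lem}
\begin{proof}
If $\nu(u)\le1$, then $|e^{i\theta[\tau_x(u(\zeta))]}|\ll1$ on $\fB$ for every word $x$, by \eqref{eq:bil}. Taking $x=p$ gives $\cE_n\ll1$.

Write $u_j=u'y$ with $u'=u_j'$. For each $x$ in \eqref{eq:rec} we have $\nu(xu')\le1$, so $xu'$ begins with a possible value of $u_{j-B}$. Therefore
\begin{equation}\label{eq:kraft}
\sum_{u'}e^{-b'|u'|}\sum_xe^{-b'B}S^*_{j-B}(xu')^2\le\cE_{j-B}.
\end{equation}
With Cauchy--Schwarz in \eqref{eq:rec}, this gives $\cE_j\ll\cE_{j-B}$.

Now let $j$ be good, and fix $u'$ with $I_j=1$. Put $\vartheta=\theta[q_{u'}]\in\R$. Since $sq_{u',0}/\kappa\le1$, we have
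\begin{equation}\label{eq:freq}
Ze^{-b-3}<|\vartheta|=\nu(u')\le Z,\qquad\text{so}\quad|\vartheta|=e^{Bb+O(B)}.
\end{equation}
It follows that $k\le|y|\le B$, where $k=\lfloor B-6B/b-1\rfloor$ satisfies $kb=Bb+O(B)$. Also $q_{u'}=q_{u'y}\,q_y^{-1}(1+\eta_{u'}\xi_y)^2$ and $\nu(u'y)\le1$. Hence
\begin{equation}\label{eq:tail}
|\vartheta|\le2\|q_y^{-1}\|=2q_{y,0}^{-1}(1+\kappa|\lambda_{y,1}|)\ll B/q_{y,0}.
\end{equation}

Set
\[
\alpha_x=\frac{\eta_{x,0}}{1+\eta_{x,0}\,\xi_{u',0}},\qquad\alpha'(z)=\frac{z_0}{1+\eta_{u',0}\,z_0},\qquad\alpha'_y=\alpha'(\xi_y).
\]
By \eqref{eq:bil} and \eqref{eq:lin}, for $z\in\fB$,
\[
\theta[\tau_x(u'(z))]=\theta[\tau_x(\xi_{u'})]+2\vartheta\,\alpha_x\,\alpha'(z)+O(1).
\]
Indeed, the higher terms of the logarithm contribute $O(Z\|q_{u'}\|)=o(1)$, and the second term in \eqref{eq:lin} contributes $O(sq_{u',0}/\kappa)=O(1)$. The first term on the right is real, and the error is holomorphic in $z$. Thus
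\[
S_j(u',z)=\sum_xe^{-b'B}c_x(z)\,e^{2i\vartheta\alpha_x\alpha'(z)},
\]
where $c_x$ is holomorphic on $\fB$ and $|c_x|\ll S_{j-B}^*(xu')$.

We evaluate this at $z=y(\zeta)$. There $\|z\|\le\frac1{10}$, and $\vartheta(\alpha'(z)-\alpha'_y)\ll B$ by \eqref{eq:tail}. Expand $c_x$ in its Taylor series in $(2z_0,2\kappa z_1)$, with coefficients $c_{x,l_0,l_1}\ll S^*_{j-B}(xu')$. Expand also $e^{2i\vartheta\alpha_x(\alpha'(z)-\alpha'_y)}$. This gives
\begin{equation}\label{eq:sepvar}
S_j^*(u'y)\le\sum_{l_0,l_1,l\ge0}5^{-l_0-l_1}\frac{(CB)^l}{l!}\,\Big|\sum_xe^{-b'B}c_{x,l_0,l_1}\,\alpha_x^l\,e^{2i\vartheta\alpha_x\alpha'_y}\Big| .
\end{equation}

The numbers $\alpha_x$ and $\alpha'_y$ are bi-Lipschitz functions of $\eta_{x,0}$ and $\xi_{y,0}$. An interval of length $O(1/|\vartheta|)$ is covered by $e^{O(B)}$ intervals of length $e^{-k(b+3)}$. So, by Lemma \ref{lem:sep}, the weights $e^{-b'B}$ and $e^{-b'|y|}$ satisfy the hypothesis of Lemma \ref{lem:sieve} with
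\[
P=P'=e^{O(B)}C^ke^{-b'k}=e^{-Bb+O(B)}.
\]
Applying Minkowski's inequality and Lemma \ref{lem:sieve} to \eqref{eq:sepvar}, and using \eqref{eq:freq}, we get
\[
\sum_ye^{-b'|y|}S_j^*(u'y)^2\le e^{-Bb+O(B)}\sum_xe^{-b'B}S_{j-B}^*(xu')^2 .
\]
Now sum over $u'$ and use \eqref{eq:kraft}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sum}]
By Lemmas \ref{lem:bad} and \ref{lem:step}, $\cE_R\le e^{-(R-n)b+O(R)}$. Since $u_R$ is a prefix of $p$,
\[
|S_R(p,\zeta^\circ)|^2\le e^{b'n}\cE_R\le e^{2nb-Rb+O(R)}.
\]
Inserting this in \eqref{eq:open} and using \eqref{eq:n} gives \eqref{eq:goal}.
\end{proof}

\section{Averaging over Teichm\"uller Space}\label{sec:avg}

In this section we prove Proposition \ref{prop:avg}. We apply Proposition \ref{prop:sum} with $\eps$ small in terms of $\sigma$ and $d$. A pair is called regular if both its members are, and we write $V_P=(F_P,\nabla F_P)$.

\begin{lem}\label{lem:count}
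Fix $X$ and $0<r\le1$. The number of regular pairs $P$ with $V_P$ in a given ball of radius $r$ is
\begin{equation}\label{eq:count1}
\ll e^{C\eps L}\big(r^{d+1}e^{2L}+r^{-2}e^L\big).
\end{equation}
For $\frac14\le|U|\le4$, the number of $(P,Q)$, both regular, with $|F_P|\le r$ and $|V_P+UV_Q|\le r$ is
\begin{equation}\label{eq:count2}
\ll e^{C\eps L}\big(r^{d+2}e^{4L}+r^{d-1}e^{3L}+r^{-4}e^{2L}\big).
\end{equation}
Here $C$ depends only on $d$.
\end{lem}
\begin{proof}
Majorize the conditions by a nonnegative function with compactly supported Fourier transform, and replace the counting measure by $\mu$. The first count is then $\ll r^{d+1}\int_{|\theta|\ll1/r}|\widehat\mu|^2$, and \eqref{eq:muhat} gives \eqref{eq:count1}. The second is
\[
\ll r^{d+2}\iint_{|\theta|,|t|\ll1/r}|\widehat\mu(\theta+(t,0))|^2\,|\widehat\mu(U\theta)|^2\,d\theta\,dt .
\]
The three terms of \eqref{eq:count2} come from the regions where both, one, or neither of the two frequencies is at most $e^{\eps L}$.
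\end{proof}

Put
\[
K_0=\beta^{-6},\qquad K_1=\beta^{11}e^{(2-2/g)L}.
\]
Since $\beta\delta K_1\ge\beta^{-1}$, a smooth dyadic partition of the frequencies gives, up to a negligible error,
\[
\varphi=\Phi_0+\sum_{K_0<K\le2K_1}\Phi_K .
\]
Here $\widehat\Phi_0$ is supported in $|t|\le2K_0$, and $\widehat\Phi_K$ in $K/2\le|t|\le2K$. We have $\int\Phi_0=\int\varphi$ and
\begin{equation}\label{eq:Phi}
\Phi_0^{(j)}(u)\ll_{j,A}K_0^{j+1}(1+K_0|u|)^{-A},\qquad\|\Phi_K\|_1\ll1,\qquad\|\Phi_K\|_\infty\ll K .
\end{equation}

\subsection{Low frequencies}

This part holds for every $X$. Since $K_0\le e^{0.06L}$ and $1/K_0$ is exponentially smaller than $\beta$, partial summation with \eqref{eq:pgt} gives
\[
\sum_{\g,\g'}\psi(\ell_\g)\psi(\ell_{\g'})\Phi_0(\ell_{\g'}-\ell_\g)=\int\varphi\int\psi^2D^2+O(e^{(2-c)L}).
\]
Inserting the factor $\chi$ affects only pairs with $\nabla F_P\ll\beta$. The irregular ones contribute $O(e^{(2-c)L})$, by \eqref{eq:short} and \eqref{eq:Phi}. For the regular ones we may assume $|F_P|\le\beta$. By \eqref{eq:count1}, they contribute
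\[
\ll K_0\,e^{C\eps L}\big(\beta^{d+1}e^{2L}+\beta^{-2}e^L\big)\ll e^{(2-c)L}.
\]

\subsection{High frequencies}

Fix one of the $O(L)$ values of $K$, and put
\[
\rho=\beta^{3/2}K^{-1/d},\qquad r=L^2\rho .
\]
Since $d\ge12$, $K^{1/d}\ll e^{L/(3g)}$ and $\sigma\le\frac1{100}$, we have
\begin{equation}\label{eq:scales}
\rho\le\beta^{3/2},\qquad K\rho^2\ge\beta^{-1},\qquad\beta\rho\ge e^{-L/7}.
\end{equation}
In particular, $\Phi_K(u)$ is negligible for $|u|\gg\beta\rho$. Cover $\cU$ by cubes $\Delta$ of side $\rho$. It suffices to show, for each of them, that
\begin{equation}\label{eq:cube}
\int_\Delta\Big|\sum_PW_P\,\Phi_K(F_P)\Big|\ll\rho^de^{(2-c)L}.
\end{equation}
Regularity now refers to the center $X_\Delta$ of $\Delta$. We consider only pairs for which $W_P$ does not vanish identically on $2\Delta$. By \eqref{eq:deriv}, their members lie in $\cP_L(X_\Delta)$. Their gradients $\nabla F_P$ have size $\gg\beta$ and vary by $O(L\rho)$ near $\Delta$. So Lemma \ref{lem:level} applies with $\alpha\asymp\beta$, both to $\Delta$ and to $2\Delta$.

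By \eqref{eq:levelb} and \eqref{eq:short}, the irregular pairs contribute to \eqref{eq:cube}
\[
\ll\frac1{\beta\rho}\int_{3\Delta}\#\{P\text{ irregular}:F_P(X)\ll\beta\rho\}\,dX\ll\rho^d\,e^{(1-c)L}e^L .
\]

For the regular pairs we take the mean square. Let $\phi_\Delta\ge\mathbf 1_\Delta$ be a bump function adapted to $2\Delta$, and put
\[
\mathcal I(P,Q)=\int\phi_\Delta\,W_PW_Q\,\Phi_K(F_P)\,\Phi_K(F_Q)\,dX .
\]
Call $(P,Q)$ \emph{tangent} if, at $X_\Delta$,
\[
|F_P|\le r,\qquad|F_Q|\le r,\qquad|\nabla F_P+U\nabla F_Q|\le r\quad\text{for some }\tfrac14\le|U|\le4 .
\]

If $(P,Q)$ is not tangent, then $\mathcal I(P,Q)$ is negligible. This is clear if one of the first two conditions fails. If the third fails, apply Fourier inversion to both factors $\Phi_K$. The phase $tF_P+t'F_Q$ then has gradient $\gg K\rho$ on $2\Delta$ and higher derivatives $O(KL)$, while the amplitude is smooth at scale $\rho$. Each integration by parts gains $L^{O(1)}(K\rho^2)^{-1}$, which is exponentially small by \eqref{eq:scales}.

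If $(P,Q)$ is tangent, then \eqref{eq:levela} and \eqref{eq:Phi} give $\mathcal I(P,Q)\ll K\rho^{d-1}/\beta$. Round $U$ to a multiple of $r/L$ and apply \eqref{eq:count2}. The number of tangent $(P,Q)$ is then
\[
\ll e^{C\eps L}\big(\rho^{d+1}e^{4L}+\rho^{d-2}e^{3L}+\rho^{-5}e^{2L}\big).
\]
Hence
\[
\rho^{-d}\sum_{P,Q}\mathcal I(P,Q)\ll\beta^{-1}e^{(4+C\eps)L}\big(K\rho^d+K\rho^{d-3}e^{-L}+K\rho^{-6}e^{-2L}\big).
\]
The first term in parentheses is $\beta^{3d/2}$. The second is at most $K^{3/d}e^{-L}\ll e^{-2L/3}$. Since $1+6/d=g/(g-1)$, the third is
\[
\beta^{-9}K^{g/(g-1)}e^{-2L}\ll\beta^2 .
\]
So the mean square is $\ll\beta e^{(4+C\eps)L}\le\beta^{1/2}e^{4L}$. By Cauchy--Schwarz this proves \eqref{eq:cube}, and with it Proposition \ref{prop:avg}.\qed

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

Countably many cubes cover $\cT_g$, so we may work in $\cU$. Let $c$ be as in Proposition \ref{prop:avg}. For an integer $L$, put $\eta=e^{-c'L}$ with $c'=\min(c/4,\sigma)$. For an interval $I\subset(L-1,L]$, let $\cN(I,\delta)$ count the unordered non-twin pairs with $|\ell_\g-\ell_{\g'}|\le\delta$ whose larger length lies in $I$.

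Take $I=(L-1,L-1+j\eta]$ with $j\le1/\eta$, and let $\delta$ run through a geometric progression of ratio $1+\eta$ in the range of Proposition \ref{prop:avg}. This gives $O(L\eta^{-2})$ choices. For each of them, we approximate from above and below:
\begin{itemize}
\item the condition on the lengths, using functions $\psi$ with transitions of width $\eta$;
\item the function $(2\delta)^{-1}\mathbf 1_{[-\delta,\delta]}$, using functions $\varphi$ with transitions of width $\eta\delta$;
\item the condition of not being twins, using two fixed functions $\chi$, which is possible because the Weil--Petersson and Euclidean norms are comparable on $\cU$.
\end{itemize}
By Proposition \ref{prop:avg} and Markov's inequality, all the resulting errors are at most $\eta e^{2L}$ outside a set of measure $O(L\eta^{-3}e^{-cL})$. This is summable in $L$. By the Borel--Cantelli lemma, for almost every $X$ and all large $L$,
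\begin{equation}\label{eq:unit}
\cN(I,\delta)=\delta\int_ID^2+O(\delta\eta e^{2L}).
\end{equation}
By monotonicity, \eqref{eq:unit} extends to all intervals $I\subset(L-1,L]$ and all $\delta$ between $\delta_L:=e^{-(2-2/g-13\sigma)L}$ and $\frac12e^{-L/3}$.

Now let $L$ be real and $\delta$ as in Theorem \ref{thm:1}. For integers $L'\ge(1-\sigma/2)L$ we have $\delta\ge\delta_{L'}$, so \eqref{eq:unit} applies at $L'$. For smaller $L'$, it gives
\[
\cN((L'-1,L'],\delta)\ll_X\max(\delta,\delta_{L'})\,e^{2L'},
\]
and these terms sum to $O_X(\delta e^{(2-\sigma)L})$. This proves \eqref{eq:main}.

Finally, suppose that the larger length of a pair lies in a short interval $I$ near $t$. Then $|x_\g-x_{\g'}|\le\xi$ amounts to $|\ell_\g-\ell_{\g'}|\le\xi(1+O(|I|))/D(t)$. Such windows are allowed in \eqref{eq:unit}, because $2-2/g-13\sigma>1$. Summing over intervals of a small fixed length, and then letting that length tend to $0$, gives $R_2(\xi)=\xi$.\qed

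\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

Put $m=k-1$. For $P=(\g_0,\dots,\g_m)$, let
\[
F_P=(\ell_{\g_i}-\ell_{\g_0})_{1\le i\le m},\qquad W_P=\chi(dF_P/\beta)\prod_i\psi(\ell_{\g_i}).
\]
Now $\chi$ is a smooth function of an $m\times d$ matrix, with bounded derivatives, which vanishes when the least singular value is small and equals $1$ when it is large. Let $\varphi$ be supported in $|u|\le L^2e^{-L}$, with $\|\partial^\alpha\varphi\|_1\ll_\alpha(e^L/\beta)^{|\alpha|}$. We claim that
\begin{equation}\label{eq:klevel}
\int_\cU\Big|\sum_PW_P\,\varphi(F_P)-\int\varphi\int\psi^kD^k\Big|\,dX\ll e^{(k-c)L}.
\end{equation}
The theorem follows from this exactly as in \S\ref{sec:thm1}, first for rational boxes and then for all boxes by monotonicity.

We follow \S\ref{sec:avg}, with
\[
\eps=\sigma/2,\qquad K_0=\beta^{-72k^2},\qquad K_1=\beta^{-2}e^L,\qquad\rho=\beta^3K^{-2/d},\qquad r=L^2\rho .
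\]
Then \eqref{eq:scales} holds and $K_0^m\le e^{L/10}$. We have $\|\Phi_K\|_1\ll1$ and $\|\Phi_K\|_\infty\ll K^m$, and $\Phi_K(u)$ is negligible for $|u|\ge\beta^{-3}/K$. The main term comes from $\Phi_0$ and \eqref{eq:pgt}, as before. The tuples with an irregular member are again removed by \eqref{eq:short} and \eqref{eq:levelb}. Two estimates for regular tuples remain.

First, inserting $\chi$ at low frequency affects only tuples with $\mathbf c\cdot dF_P\ll\beta$ for some unit vector $\mathbf c$. We may take $\mathbf c$ in a net of size $O((L/\beta)^m)$. Argue as in Lemma \ref{lem:count}, using \eqref{eq:muhat} for one geodesic whose coefficient is $\gg1$ and the trivial bound for the others. These tuples then contribute
\[
\ll K_0^m\,\beta^{-2k}\big(\beta^{d/2}+e^{-L/2}\big)e^{kL}\ll e^{(k-c)L},
\]
since $d/2>73k^3$.

Second, we must bound the mean square on a cube $\Delta$. Let $j$ be the number of singular values of the $2m\times d$ matrix $d(F_P,F_Q)$ at $X_\Delta$ which are at most $r$. If $j=0$, then $\mathcal I(P,Q)$ is negligible by integration by parts. Otherwise we apply \eqref{eq:levela} in the other $2m-j$ singular directions, and obtain
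\begin{equation}\label{eq:Ij}
\mathcal I(P,Q)\ll K^{2m}\rho^d\Big(\frac{\beta^{-3}}{K\rho^2}\Big)^{2m-j}\le\rho^{d-6m}K^j .
\end{equation}

We count the $(P,Q)$ with a given $j\ge1$. For each of them there is a $j\times2m$ matrix $(\mathbf c,\mathbf c')$ with orthonormal rows such that
\[
\mathbf c\,dF_P+\mathbf c'dF_Q\ll r .
\]
The singular values of $dF_P$ and $dF_Q$ are $\gg\beta$ and $\ll L$. So $j\le m$, and each of $\mathbf c,\mathbf c'$ has $j$ singular values $\gg\beta/L^2$. These properties survive rounding the entries to multiples of $\rho$, which leaves $O(\rho^{-2m^2})$ choices.

Let $c_1,\dots,c_m\in\R^j$ be the columns of $\mathbf c$, put $c_0=-\sum_{i\ge1}c_i$, and define $c'_i$ in the same way. As in Lemma \ref{lem:count}, the count for one choice is bounded by a constant times the average of
\begin{equation}\label{eq:prod}
\prod_{i=0}^m|\widehat\mu(0,\Theta c_i)|\,|\widehat\mu(0,\Theta c_i')|
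\end{equation}
over $d\times j$ matrices $\Theta$ with $|\Theta|\ll1/r$. Split this set according to which of the $2k$ frequencies exceed $e^{\eps L}$. By symmetry, we may assume that $a$ of the $\Theta c_i$ do, and at least $a$ of the $\Theta c_i'$. Then \eqref{eq:prod} is $\ll\beta^{-k}r^{-2k}e^{(2k-a)L}$.

Any $m$ of the vectors $c_0,\dots,c_m$ form a matrix with $j$ singular values $\gg\beta/L^2$. So the $k-a$ vectors with small frequencies have at least $j'$ such singular values, where $j'=j$ if $a=0$, and $j'=\max(j-a+1,0)$ otherwise. This part of the set of $\Theta$ therefore has relative measure
\[
\ll(rL^2e^{\eps L}/\beta)^{dj'}\le K^{-2j'}.
\]
If $a=0$, then $K^{j-2j'}\le K^{-1}$. If $a\ge1$, then
\[
K^{j-2j'}e^{-aL}\le K^{a-1}e^{-aL}\ll\beta^{-2k}K^{-1}.
\]
Together with \eqref{eq:Ij}, this gives
\[
\rho^{-d}\sum_{P,Q}\mathcal I(P,Q)\ll\rho^{-6k^2}K^{-1}e^{2kL}\le K^{-1/2}e^{2kL},
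\]
because $K\ge\beta^{-72k^2}$ and $d\ge48k^2$. This proves \eqref{eq:klevel}.\qed

\end{document}
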